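\documentclass[10pt]{article}

\usepackage[margin=2.6cm]{geometry}
\usepackage{cite}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{\textbf{Classification of bounded solutions of the \\ fractional Allen--Cahn equation on the line}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
All bounded solutions of the equation $(-\Delta)^s u=u-u^3$ on the real line are determined for every order $s\in(0,1)$. It is shown that each of them is a constant, a monotone layer, or a translate of a member of one family of odd periodic solutions. No symmetry, minimality or behavior at infinity is assumed. A bounded solution is determined by its value and slope at one point, and the periodic solutions are parametrized by a conserved quantity. The results hold for a class of odd nonlinearities that also contains the Peierls--Nabarro nonlinearity.
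\end{abstract}

\section{Introduction}

The problem of finding all bounded solutions of the one-dimensional fractional Allen--Cahn equation is studied. For the classical equation $-u''=u-u^3$ the answer follows from conservation of energy: a bounded solution is constant, monotone or periodic. When $-u''$ is replaced by $(-\Delta)^s u$, there is no phase plane, and the known results concern particular classes of solutions. Existence and uniqueness of monotone layers were established in \cite{CSM,CS2,PSV}. Periodic solutions were constructed in \cite{GZD,BGQ}, and symmetry of periodic constrained minimizers of nonlocal energies was proved in \cite{CCM}. These results leave open whether there are other bounded solutions, such as periodic solutions without symmetry, quasi-periodic solutions, or irregular infinite chains of layers.

To the best of the author's knowledge, complete lists of bounded solutions have been obtained only for special equations with $s=1/2$ that can be solved explicitly. Amick and Toland \cite{AT} treated the stationary Benjamin--Ono equation, and Toland \cite{T} treated the Peierls--Nabarro equation. Their arguments use complex analysis and the exact form of the nonlinearity. For general $s$ and general nonlinearities, a Hamiltonian identity is available \cite{CSM,CS1}. However, the state of a nonlocal equation at a point is infinite-dimensional, and one conservation law does not by itself determine it.

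In this paper, the complete list is obtained for all $s\in(0,1)$ and for a class of nonlinearities containing $u-u^3$. The equation is written as a constraint on the left and right exponential means of the solution. The means of an arbitrary solution are then compared with the means of the periodic solutions. The comparison yields a bounded monotone quantity, which is shown to vanish. It follows that a solution with a critical point is constant or belongs to the periodic family.

\section{Description of the approach}

\subsection{Fractional Allen--Cahn equation}

The equation under study is
\begin{equation}
\label{eq}
(-\Delta)^s u=f(u), \qquad x\in\R, \quad s\in(0,1),
\end{equation}
where $(-\Delta)^s$ has the Fourier symbol $|k|^{2s}$. It is assumed that
\begin{equation}
\label{f}
f\in C^\infty[-1,1] \text{ is odd}, \qquad f(1)=0, \qquad uf'(u)<f(u) \ \text{ for } 0<u\le1.
\end{equation}
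Examples are $u-u^3$ and $\sin\pi u$. By (\ref{f}), the ratio $f(u)/u$ strictly decreases on $(0,1]$. Hence $f>0$ on $(0,1)$, $f'(0)>0$ and $f'(1)<0$. Set
$$
F(u)=\int_0^u f(t)\,dt, \qquad \ell_0=\pi f'(0)^{-1/(2s)}.
$$

A \textit{solution} means a function $u:\R\to[-1,1]$ satisfying (\ref{eq}) in the sense of distributions. The following regularity estimates are standard \cite{Sil}: if $u$ and $(-\Delta)^s u$ are bounded, then $u$ is uniformly H\"older continuous; if moreover $(-\Delta)^s u\in C^\gamma(\R)$, then $u\in C^{\gamma+2s}(\R)$, for non-integer $\gamma$ and $\gamma+2s$. By iteration, every solution is smooth, and
\begin{equation}
\label{reg}
\sup_{\R}|u^{(k)}|\le C_k(s,f), \qquad k=1,2,\ldots
\end{equation}

At a global maximum of a nonconstant solution one has $(-\Delta)^s u>0$. Therefore $|u|<1$ everywhere unless $u\equiv\pm1$. For $f(u)=u-u^3$, the restriction $|u|\le1$ holds for every bounded solution. Indeed, a limit of translates attains the value $\sup u$, so that $f(\sup u)\ge0$; the infimum is treated in the same way.

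A \textit{layer} is a solution $Q$ with $Q'>0$ and $Q(\pm\infty)=\pm1$. Cabr\'e and Sire \cite{CS2} proved that a layer exists and is unique up to translations if $f$ is smooth, $f(\pm1)=0$, $f'(\pm1)<0$, and $F<F(1)=F(-1)$ on $(-1,1)$. All these conditions follow from (\ref{f}).

\begin{theorem}
Let $s\in(0,1)$ and let $f$ satisfy (\ref{f}). For every $\ell>\ell_0$ there is exactly one odd solution $U(\cdot,\ell)$ of Eq.~(\ref{eq}) that is positive on $(0,\ell)$ and satisfies $U(x+\ell,\ell)=-U(x,\ell)$. Moreover, the following statements hold.
\begin{enumerate}
\item[(a)] Every solution is one of the constants $0,\pm1$, a translate of $Q(x)$ or $Q(-x)$, or a translate of some $U(\cdot,\ell)$.
\item[(b)] Two solutions that have the same value and the same derivative at one point coincide.
\item[(c)] The value of the conserved quantity (\ref{H}) on $U(\cdot,\ell)$ is an increasing bijection of $(\ell_0,\infty)$ onto $(0,F(1))$.
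\end{enumerate}
\end{theorem}

\subsection{Exponential means and the conservation law}

For $\lambda>0$, the left and right exponential means are defined by
$$
M^\pm_\lambda u(x)=\int_0^\infty\lambda e^{-\lambda r}u(x\pm r)\,dr.
$$
They commute with differentiation and satisfy
\begin{equation}
\label{ode}
M^-_\lambda u'=\lambda(u-M^-_\lambda u), \qquad M^+_\lambda u'=\lambda(M^+_\lambda u-u).
\end{equation}
By uniqueness of the Laplace transform, the numbers $M^\pm_\lambda u(x)$, $\lambda>0$, at a single point $x$ determine $u$. Applying (\ref{ode}) twice gives
\begin{equation}
\label{N}
N_\lambda u:=2u-M^-_\lambda u-M^+_\lambda u=-\lambda^{-2}(M^-_\lambda+M^+_\lambda)u''.
\end{equation}
The symbol of $N_\lambda$ is $2k^2/(k^2+\lambda^2)$. Hence Balakrishnan's formula \cite{Bal} takes the form
\begin{equation}
\label{rep}
(-\Delta)^s u=\int_0^\infty N_\lambda u\,d\mu, \qquad d\mu=\frac{\sin\pi s}{\pi}\,\lambda^{2s-1}d\lambda.
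\end{equation}
By (\ref{reg}) and (\ref{N}), all solutions satisfy $|N_\lambda u|\le C/(1+\lambda^2)$ with the same constant $C$. This bound is $\mu$-integrable.

It follows from (\ref{ode}) that
$$
\left[(u-M^-_\lambda u)(M^+_\lambda u-u)\right]'=-u'N_\lambda u.
$$
Both the product in brackets and its derivative are bounded by $C/(1+\lambda^2)$. Therefore the quantity
\begin{equation}
\label{H}
H[u]=F(u)+\int_0^\infty(u-M^-_\lambda u)(M^+_\lambda u-u)\,d\mu
\end{equation}
does not depend on $x$ for any solution $u$. This is a version of the Hamiltonian identity of \cite{CSM,CS1}. The integral in (\ref{H}) is a positive multiple of
$$
\int_{-\infty}^x\int_x^\infty\frac{(u(x)-u(t))(u(r)-u(x))}{(r-t)^{2+2s}}\,dr\,dt.
$$
Fluxes of this kind, taken over pairs of points separated by $x$, appear in the conservation laws for time-fractional equations \cite{AKPS,Luk}.

The proof uses a second quantity built from the same means. For a solution $u$ with a primitive $w$, one selects at each point $x$ the periodic solution whose value is $u(x)$ and whose mean-zero primitive equals $w(x)$. The differences between the left means and between the right means are then measured in $L^1(\mu)$. Section~\ref{sec:per} shows that this selection is possible and has a monotonicity property. Section~\ref{sec:gen} carries out the comparison.

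\section{Periodic solutions}
\label{sec:per}

\subsection{Existence and dependence on the period}

Existence of periodic solutions is known \cite{GZD,BGQ}. The additional properties needed below are derived here by the classical method of concave operators \cite{Kr}.

\begin{lemma}
\label{L1}
For $\ell>\ell_0$, the solution $U(\cdot,\ell)$ described in the Theorem exists and is unique. The function $P(\xi,\ell)=U(\ell\xi,\ell)$ is smooth on $\R\times(\ell_0,\infty)$, and
$$
P_\xi>0 \ \text{ for } |\xi|<\tfrac12, \qquad P_\ell>0 \ \text{ for } 0<\xi<1.
$$
Furthermore, $P\to0$ uniformly as $\ell\downarrow\ell_0$, and $P(\xi,\ell)\to1$ for every $\xi\in(0,1)$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
Let $X$ be the space of continuous odd functions with $\varphi(\xi+1)=-\varphi(\xi)$. Such functions are even about $1/2$. Inequalities between them are understood on $(0,1)$. Put $\kappa=\ell^{2s}$, take $b>\kappa\max|f'|$, and let $R=((-\Delta)^s+b)^{-1}$. The equation for $P$ is
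$$
P=\mathcal{T}P:=R\,(\kappa f(P)+bP).
$$
By Kato's formula \cite{Ka},
$$
R=\frac{\sin\pi s}{\pi}\int_0^\infty\frac{\rho^s}{\rho^{2s}+2b\rho^s\cos\pi s+b^2}\,(\rho-\partial_\xi^2)^{-1}\,d\rho.
$$
Thus $R$ is convolution with a positive kernel of mass $1/b$. On $X$, the operator $(\rho-\partial_\xi^2)^{-1}$ is the Dirichlet resolvent on $(0,1)$. The maximum principle and Hopf's lemma give
\begin{equation}
\label{pos}
\varphi\in X,\ \ \varphi\ge0,\ \ \varphi\not\equiv0 \quad\Longrightarrow\quad R\varphi\ge c\sin\pi\xi \ \text{ for some } c>0.
\end{equation}

\textit{Existence.} The map $\mathcal{T}$ preserves order and maps $\{\varphi\in X:0\le\varphi\le1\}$ into itself. Since
$$
(\mathcal{T}\varphi)'=R\,\big((\kappa f'(\varphi)+b)\varphi'\big),
$$
it also preserves the property $\varphi'\ge0$ on $(-1/2,1/2)$, by (\ref{pos}) translated by $1/2$. As $\kappa f'(0)>\pi^{2s}$, one has $\mathcal{T}(\varepsilon\sin\pi\xi)\ge\varepsilon\sin\pi\xi$ for small $\varepsilon>0$. The iterates of this function increase to a positive solution $P$. Applying the translated form of (\ref{pos}) once more gives $P_\xi>0$ on $(-1/2,1/2)$.

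\textit{Uniqueness.} Let $P_1,P_2\in X$ be positive solutions. Both are comparable to $\sin\pi\xi$, so there is a largest $t\in(0,1]$ with $P_2\ge tP_1$. If $t<1$, then $f(tP_1)>tf(P_1)$, and (\ref{pos}) yields
$$
P_2\ge\mathcal{T}(tP_1)\ge tP_1+c\sin\pi\xi.
$$
This contradicts the choice of $t$. Hence $P_2\ge P_1$, and equality follows by symmetry.

\textit{Dependence on $\ell$.} Let $K\varphi=R((\kappa f'(P)+b)\varphi)$. This operator preserves order. By (\ref{f}) and (\ref{pos}),
$$
KP=P-\kappa R\,\big(f(P)-Pf'(P)\big)\le(1-c)P
$$
for some $c>0$. Thus $K$ is a strict contraction in the norm $\sup_{(0,1)}|\varphi/P|$, which is finite on $X\cap C^1$. On the Sobolev space $X\cap H^k(\R/2\Z)$, $k\ge2$, the operator $K$ is compact and $1-K$ is injective, hence invertible.

The implicit function theorem gives a smooth local branch of solutions in each of these spaces. Its members are positive because they are $C^1$-close to $P$. By uniqueness, $P$ is smooth in $(\xi,\ell)$. Differentiation with $b$ fixed gives
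$$
\partial_\kappa P=\sum_{j\ge0}K^jRf(P)>0.
$$

\textit{Limits.} Testing the equation with $\sin\pi\xi$ gives
$$
\int_0^1\left(f(P)-(\pi/\ell)^{2s}P\right)\sin\pi\xi\,d\xi=0.
$$
Since $P$ is monotone in $\ell$, one can pass to the limit at both ends of $(\ell_0,\infty)$. At $\ell_0$ the limit of $P$ vanishes almost everywhere, because $f(u)<f'(0)u$ on $(0,1]$. The convergence is uniform by (\ref{reg}). At infinity the limit is positive and is a zero of $f$ almost everywhere. Being monotone on $(0,1/2]$ and even about $1/2$, it equals $1$ on $(0,1)$.
\end{proof}

\subsection{Coordinates on the family of periodic solutions}

In what follows, a prime denotes $\partial_x$, and the subscript $\ell$ on a function of $(x,\ell)$ denotes differentiation at fixed $x$. Introduce
$$
W(x,\ell)=\int_{\ell/2}^xU(t,\ell)\,dt, \qquad Y(x,\ell)=P_\ell(x/\ell,\ell), \qquad Z(x,\ell)=\int_{\ell/2}^xY(t,\ell)\,dt.
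$$
The functions $W$ and $Z$ are even, change sign under the shift by $\ell$, and are negative on $(-\ell/2,\ell/2)$. In particular, $W$ is the primitive of $U$ with zero mean. From $U=P(x/\ell,\ell)$ and $W=\ell\int_{1/2}^{x/\ell}P\,d\xi$ one finds
\begin{equation}
\label{dl}
U_\ell=Y-\frac{xU'}{\ell}, \qquad W_\ell=Z+\frac{W-xU}{\ell}.
\end{equation}
Let $\Pi=(-1,1)\times\R$.

\begin{lemma}
\label{L2}
The map $(\xi,\ell)\mapsto(U(\ell\xi,\ell),W(\ell\xi,\ell))$ is a diffeomorphism of $(\R/2\Z)\times(\ell_0,\infty)$ onto $\Pi\setminus\{0\}$.
\end{lemma}

\begin{proof}
By (\ref{dl}),
\begin{equation}
\label{jac}
J:=\frac{\partial(W,U)}{\partial(x,\ell)}=UU_\ell-U'W_\ell=UY-U'\left(Z+\frac{W}{\ell}\right).
\end{equation}
By Lemma~\ref{L1}, both $UY$ and $-U'(Z+W/\ell)$ are nonnegative. The first vanishes only on $\ell\Z$ and the second only on $\ell/2+\ell\Z$. Hence $J>0$, and the map is a local diffeomorphism. It omits the origin, since $W\ne0$ at the zeros of $U$.

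The map is proper. Indeed, as $\ell\downarrow\ell_0$ its values tend to the origin uniformly in $\xi$. As $\ell\to\infty$, it suffices by symmetry to take $0\le\xi\le1/2$. If $\xi\ge1/4$, then $U\ge P(1/4,\ell)\to1$. If $\xi\le1/4$, then $|W|\ge\ell P(1/4,\ell)/4\to\infty$.

Thus the map is a covering of $\Pi\setminus\{0\}$. For fixed $\ell$, the image curve passes once through each of the four quadrants, so it winds once around the origin. Therefore the covering has one sheet.
\end{proof}

For $z=(v,w)\in\Pi\setminus\{0\}$, let $U_z=U(\cdot+\tau,\ell)$, where $U(\tau,\ell)=v$ and $W(\tau,\ell)=w$. Put also $U_0\equiv0$. Define
$$
\alpha_\lambda(z)=M^-_\lambda U_z(0), \qquad \beta_\lambda(z)=M^+_\lambda U_z(0), \qquad S(z)=U_z'(0).
$$
These functions are smooth on $\Pi\setminus\{0\}$. By Lemma~\ref{L1}, $\alpha_\lambda$ and $\beta_\lambda$ are also continuous at the origin. Translation of $U_z$ moves the point $z$ along the vector field $S\partial_v+v\partial_w$. Hence (\ref{ode}) gives
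\begin{equation}
\label{tr}
(S\partial_v+v\partial_w)\alpha_\lambda=\lambda(v-\alpha_\lambda), \qquad
(S\partial_v+v\partial_w)\beta_\lambda=\lambda(\beta_\lambda-v).
\end{equation}

\subsection{Monotonicity of the exponential means}

The primitive was chosen as the second coordinate because of the following property.

\begin{lemma}
\label{L3}
For every $\lambda>0$, one has $\partial_v\alpha_\lambda\ge0$ and $\partial_v\beta_\lambda\ge0$ on $\Pi\setminus\{0\}$.
\end{lemma}

\begin{proof}
Reflection gives $\beta_\lambda(v,w)=\alpha_\lambda(v,-w)$, and also $\alpha_\lambda(-z)=-\alpha_\lambda(z)$. By continuity, it is enough to treat $\alpha_\lambda$ for $v>0$, that is, at the points $(U,W)(x,\ell)$ with $0<x<\ell$.

Write $M=M^-_\lambda$ and $y=MW$. Then $MU=y'=\lambda(W-y)$, and
$$
\partial_v\alpha_\lambda=\frac1J\,\frac{\partial(W,y')}{\partial(x,\ell)}=\frac{\lambda a}{J}, \qquad a:=y'W_\ell-Uy_\ell.
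$$
It has to be shown that $a\ge0$ on $(0,\ell)$. By (\ref{ode}),
$$
(e^{\lambda x}y')'=\lambda e^{\lambda x}U, \qquad (e^{\lambda x}y_\ell)'=\lambda e^{\lambda x}W_\ell.
$$
Together with $(W_\ell/U)'=J/U^2$, these relations give
\begin{equation}
\label{a}
\left(\frac{e^{\lambda x}a}{U}\right)'=\frac{e^{\lambda x}J}{U^2}\,y' \qquad \text{on } (0,\ell).
\end{equation}

The function $e^{\lambda x}y'$ strictly increases on $[0,\ell]$, and $y'(\ell)=-y'(0)$. So $y'$ has exactly one zero $x_1$ in $(0,\ell)$, where it passes from negative to positive values. Since $y(x+\ell)=-y(x)$, it follows that $y(x_1)=\min_\R y<0$. By (\ref{a}), the function $e^{\lambda x}a/U$ attains its minimum at $x_1$, where it equals $-e^{\lambda x_1}y_\ell(x_1)$. It remains to prove that $y_\ell(x_1)\le0$.

Let $g$ be either $W$ or $Z$. The symmetries of $g$ give
$$
Mg(0)=\frac{\lambda}{1+e^{-\lambda\ell}}\int_0^{\ell/2}\left(e^{-\lambda r}-e^{-\lambda(\ell-r)}\right)g(r)\,dr\le0.
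$$
Also $(e^{\lambda x}Mg)'=\lambda e^{\lambda x}g\le0$ on $[0,\ell/2]$. Hence $Mg\le0$ on $[0,\ell/2]$. For $g=W$ this yields $y'(\ell/2)=-\lambda y(\ell/2)\ge0$, so that $x_1\le\ell/2$. For $g=Z$ it then yields $MZ(x_1)\le0$.

Finally,
$$
M(xU)=xMU-\lambda^{-1}M^2U=xy'-(y-My).
$$
Applying $M$ to the second formula in (\ref{dl}), one obtains
$$
y_\ell=MZ+\frac{2y-My-xy'}{\ell}.
$$
At $x_1$ one has $y'=0$ and $My\ge\min y=y(x_1)$. Therefore $y_\ell(x_1)\le y(x_1)/\ell<0$.
\end{proof}

\section{Arbitrary bounded solutions}
\label{sec:gen}

\subsection{Comparison with periodic solutions}

Let $u$ be any solution with $|u|<1$. For $x,w\in\R$ and $\lambda>0$ put
\begin{equation}
\label{AB}
A_\lambda=M^-_\lambda u(x)-\alpha_\lambda(u(x),w), \qquad B_\lambda=M^+_\lambda u(x)-\beta_\lambda(u(x),w).
\end{equation}

\begin{lemma}
\label{L4}
For every $(x,w)\in\R^2$, either $A_\lambda\ge0\ge B_\lambda$ for all $\lambda>0$, or $A_\lambda\le0\le B_\lambda$ for all $\lambda>0$.
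\end{lemma}

\begin{proof}
The set of pairs $(x,w)$ for which the assertion holds is closed. Let
$$
w(x)=c+\int_0^xu(t)\,dt, \qquad z(x)=(u(x),w(x)).
$$
By Sard's theorem, for almost every $c$ the number $0$ is not a critical value of $w$. For such $c$ the curve $z(x)$ avoids the origin. It suffices to fix such a $c$ and to prove the assertion at $(x,w(x))$ for almost every $x$. From now on, $A_\lambda$ and $B_\lambda$ are regarded as functions of $x$ along this curve.

\textit{Step 1. Equations for the differences.} Put
$$
m(x)=S(z(x))-u'(x), \qquad p_\lambda(x)=\partial_v\alpha_\lambda(z(x)), \qquad q_\lambda(x)=\partial_v\beta_\lambda(z(x)).
$$
Since $w'=u$, relations (\ref{ode}) and (\ref{tr}) give
\begin{equation}
\label{sys}
A_\lambda'=-\lambda A_\lambda+p_\lambda m, \qquad B_\lambda'=\lambda B_\lambda+q_\lambda m.
\end{equation}
Here $m$ does not depend on $\lambda$, and $p_\lambda,q_\lambda\ge0$ by Lemma~\ref{L3}.

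Because $U_{z(x)}(0)=u(x)$, one has $A_\lambda+B_\lambda=N_\lambda U_{z(x)}(0)-N_\lambda u(x)$. Both $u$ and $U_{z(x)}$ solve Eq.~(\ref{eq}). Therefore
\begin{equation}
\label{con}
|A_\lambda+B_\lambda|\le\frac{C}{1+\lambda^2}, \qquad \int_0^\infty(A_\lambda+B_\lambda)\,d\mu=0,
\end{equation}
where $C$ does not depend on $x$.

The derivative $(A_\lambda+B_\lambda)'$ is $O((1+\lambda^2)^{-1})$ locally uniformly in $x$. For the term $N_\lambda u$ this follows from (\ref{reg}) and (\ref{N}). For the other term, write $U_{z(x)}=U(\cdot+\tau,\ell)$, where $\tau$ and $\ell$ are smooth functions of $x$ by Lemma~\ref{L2}. If $\lambda\ge1$, use (\ref{N}) and the fact that the first derivatives of $U''(\tau+r,\ell)$ in $\tau$ and $\ell$ are $O(1+|r|)$. If $\lambda\le1$, differentiate the formula
\begin{equation}
\label{half}
M^\pm_\lambda U(\tau,\ell)=\frac{1}{1+e^{-\lambda\ell}}\int_0^\ell\lambda e^{-\lambda r}U(\tau\pm r,\ell)\,dr.
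\end{equation}
Consequently, the identity in (\ref{con}) can be differentiated:
\begin{equation}
\label{dcon}
\int_0^\infty(A_\lambda+B_\lambda)'\,d\mu=0.
\end{equation}

\textit{Step 2. A monotone quantity.} This step is an $L^1$ estimate of the type used for scalar conservation laws \cite{Kru}. Define
$$
\Phi(x)=\int_0^\infty\left(|A_\lambda|-|B_\lambda|\right)d\mu.
$$
Since $\big||A_\lambda|-|B_\lambda|\big|\le|A_\lambda+B_\lambda|$, the function $\Phi$ is bounded on $\R$ by (\ref{con}). Let $\sigma(x)=1$ if $m(x)\ge0$, and $\sigma(x)=-1$ otherwise. Put
$$
d_\lambda=(|A_\lambda|-\sigma A_\lambda)+(|B_\lambda|+\sigma B_\lambda), \qquad D(x)=\int_0^\infty\lambda\,d_\lambda\,d\mu.
$$
Both brackets are nonnegative, and $d_\lambda\le8$.

For each $\lambda$ and almost every $x$, it follows from (\ref{sys}) that
\begin{align*}
(|A_\lambda|-|B_\lambda|)'&=-\lambda(|A_\lambda|+|B_\lambda|)+m\,(p_\lambda\sgn A_\lambda-q_\lambda\sgn B_\lambda)\\
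&\le-\lambda(|A_\lambda|+|B_\lambda|)+\sigma m\,(p_\lambda+q_\lambda)\\
&=-\lambda d_\lambda+\sigma\,(A_\lambda+B_\lambda)'.
\end{align*}
Integrate this inequality over $[x_1,x_2]$ and then with respect to $\mu$. The last term is absolutely integrable. It contributes zero by (\ref{dcon}), because $\sigma$ does not depend on $\lambda$. Thus
\beg{equation}
\label{mon}
\Phi(x_2)+\int_{x_1}^{x_2}D\,dx\le\Phi(x_1), \qquad x_1<x_2.
\end{equation}

\textit{Step 3. Vanishing of $\Phi$.} By (\ref{mon}), the bounded function $\Phi$ is nonincreasing and $D$ is integrable on $\R$. By (\ref{con}),
$$
\Phi=\int_0^\infty\left[(|A_\lambda|-\sigma A_\lambda)-(|B_\lambda|+\sigma B_\lambda)\right]d\mu.
$$
Hence, for every $\varepsilon>0$,
$$
|\Phi(x)|\le\int_0^\infty d_\lambda\,d\mu\le8\mu\big((0,\varepsilon)\big)+\frac{D(x)}{\varepsilon}.
$$
There are sequences tending to $+\infty$ and to $-\infty$ along which $D\to0$. Since $\mu((0,\varepsilon))\to0$ as $\varepsilon\to0$, it follows that $\Phi(\pm\infty)=0$. So $\Phi\equiv0$, and (\ref{mon}) gives $D(x)=0$ for almost every $x$. At such a point $d_\lambda=0$ for all $\lambda$, by continuity in $\lambda$. This means that $\sigma A_\lambda\ge0\ge\sigma B_\lambda$.
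\end{proof}

\begin{lemma}
\label{L5}
If $u(x_0)=U_z(0)$ and $u'(x_0)=U_z'(0)$ for some $x_0\in\R$ and $z\in\Pi$, then $u(x_0+\cdot)=U_z$.
\end{lemma}

\begin{proof}
Write $z=(u(x_0),w)$ and $g=u(x_0+\cdot)-U_z$. Then $g(0)=g'(0)=0$, and the quantities (\ref{AB}) at $(x_0,w)$ are $A_\lambda=M^-_\lambda g(0)$ and $B_\lambda=M^+_\lambda g(0)$. By (\ref{ode}), $N_\lambda g'(0)=\lambda(A_\lambda-B_\lambda)$. Differentiating Eq.~(\ref{eq}) for both solutions and using (\ref{rep}), one finds
$$
\int_0^\infty\lambda(A_\lambda-B_\lambda)\,d\mu=(-\Delta)^sg'(0)=f'(u(x_0))\,g'(0)=0.
$$
By Lemma~\ref{L4}, all the numbers $A_\lambda$ and $-B_\lambda$ have the same sign. Hence they all vanish, and $g\equiv0$ by uniqueness of the Laplace transform.
\end{proof}

\subsection{Classification of solutions}

Statement (a) of the Theorem can now be proved. Let $u$ be a solution other than $\pm1$, so that $|u|<1$.

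\textbf{Case 1.} \textit{The solution has a critical point $x_0$.} Take $z=(u(x_0),0)$. If $z\ne0$, then $U_z'(0)=0$, because $U'$ vanishes at the zeros of $W$. The same is true for $z=0$. By Lemma~\ref{L5}, either $u\equiv0$ or $u$ is a translate of some $U(\cdot,\ell)$.

\textbf{Case 2.} \textit{The solution has no critical points.} Then $u$ is strictly monotone and has two different limits at $\pm\infty$. By (\ref{reg}), $u'\to0$ at infinity. Passing to the limit in the equation along translates shows that both limits are zeros of $f$, so they belong to $\{-1,0,1\}$.

Suppose that one of the limits is $0$. Note that $S(0,1)<0<S(0,-1)$. Therefore, at a point $x_0$ sufficiently far in the corresponding direction,
$$
u(x_0)\ne0, \qquad S(u(x_0),1)<u'(x_0)<S(u(x_0),-1).
$$
By continuity, $u'(x_0)=S(u(x_0),w)$ for some $w\in(-1,1)$. Lemma~\ref{L5} then shows that $u$ is periodic, which is a contradiction. Hence the limits are $-1$ and $1$, and either $u(x)$ or $u(-x)$ is a layer. Uniqueness of the layer completes the proof of (a).

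To prove (b), take two solutions with the same value and derivative at some point. If one of them is $\pm1$, so is the other, since it attains this value. If one of them is zero or a nonconstant periodic solution, Lemma~\ref{L5} applies. In the remaining case both are monotone in the same direction. They are then translates of the same strictly monotone function, and they coincide because they agree at one point.

\subsection{Values of the conserved quantity}

It remains to prove (c). Put $h(\ell)=H[U(\cdot,\ell)]$ and $\gamma_\lambda(\ell)=M^+_\lambda U(0,\ell)$. By (\ref{half}), $\gamma_\lambda(\ell)>0$. Since $U$ is odd, evaluation of (\ref{H}) at $x=0$ gives
$$
h(\ell)=\int_0^\infty\gamma_\lambda(\ell)^2\,d\mu.
$$
Apply Lemma~\ref{L4} to $u=U(\cdot,\ell_1)$ with $x=0$ and $w=W(0,\ell_2)$. It shows that $\gamma_\lambda(\ell_1)-\gamma_\lambda(\ell_2)$ does not change sign as $\lambda$ varies. If $h(\ell_1)=h(\ell_2)$, this difference must vanish identically, and so $\ell_1=\ell_2$. Thus $h$ is injective.

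By dominated convergence, $h$ is continuous and tends to $0$ as $\ell\downarrow\ell_0$. As $\ell\to\infty$, Lemma~\ref{L1} gives $U(\ell/2+\cdot,\ell)\to1$ locally uniformly. Evaluation of (\ref{H}) at $x=\ell/2$ then shows that $h(\ell)\to F(1)$. This proves (c) and completes the proof of the Theorem.

For a layer, letting $x\to\infty$ in (\ref{H}) gives $H=F(1)$. The resulting list for the Allen--Cahn nonlinearity is given in Table~\ref{tab}.

\begin{table}[ht]
\centering
\caption{Bounded solutions of $(-\Delta)^su=u-u^3$ on $\R$, up to translations}
\label{tab}
\smallskip
\begin{tabular}{lll}
\hline\noalign{\smallskip}
Value of $H$ & Solutions & Type\\
\noalign{\smallskip}\hline\noalign{\smallskip}
$H=0$ & $0$ & constant\\
$0<H<1/4$ & $U(x,h^{-1}(H))$ & periodic, with minimal period $2h^{-1}(H)>2\pi$\\
$H=1/4$ & $Q(x)$, $Q(-x)$ & strictly monotone\\
$H=1/4$ & $1$, $-1$ & constant\\
\noalign{\smallskip}\hline
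\end{tabular}
\end{table}

\section{Conclusion}

For every $s\in(0,1)$, the bounded solutions of the fractional Allen--Cahn equation on the line have the same structure as those of the classical equation. In particular, the nonconstant solutions on a circle of length $T$ are exactly the translates of $U(\cdot,T/(2k))$ with integers $1\le k<T/(2\ell_0)$. The proof relies on the oddness of $f$ and on the monotonicity of $f(u)/u$. Nonlinearities without these properties are not covered.

\begin{thebibliography}{99}

\bibitem{CSM} X. Cabr\'e, J. Sol\`a-Morales, Layer solutions in a half-space for boundary reactions, Comm. Pure Appl. Math. 58 (2005), 1678--1732.

\bibitem{CS2} X. Cabr\'e, Y. Sire, Nonlinear equations for fractional Laplacians II: Existence, uniqueness, and qualitative properties of solutions, Trans. Amer. Math. Soc. 367 (2015), 911--941.

\bibitem{PSV} G. Palatucci, O. Savin, E. Valdinoci, Local and global minimizers for a variational energy involving a fractional norm, Ann. Mat. Pura Appl. 192 (2013), 673--718.

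\bibitem{GZD} C. Gui, J. Zhang, Z. Du, Periodic solutions of a semilinear elliptic equation with a fractional Laplacian, J. Fixed Point Theory Appl. 19 (2017), 363--373.

\bibitem{BGQ} B. Barrios, J. Garc\'ia-Meli\'an, A. Quaas, Periodic solutions for the one-dimensional fractional Laplacian, arXiv:1803.08739.

\bibitem{CCM} X. Cabr\'e, G. Csat\'o, A. Mas, Periodic solutions to integro-differential equations: variational formulation, symmetry, and regularity, preprint (2024).

\bibitem{AT} C. J. Amick, J. F. Toland, Uniqueness and related analytic properties for the Benjamin--Ono equation: a nonlinear Neumann problem in the plane, Acta Math. 167 (1991), 107--126.

\bibitem{T} J. F. Toland, The Peierls--Nabarro and Benjamin--Ono equations, J. Funct. Anal. 145 (1997), 136--150.

\bibitem{CS1} X. Cabr\'e, Y. Sire, Nonlinear equations for fractional Laplacians, I: Regularity, maximum principles, and Hamiltonian estimates, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014), 23--53.

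\bibitem{Sil} L. Silvestre, Regularity of the obstacle problem for a fractional power of the Laplace operator, Comm. Pure Appl. Math. 60 (2007), 67--112.

\bibitem{Bal} A. V. Balakrishnan, Fractional powers of closed operators and the semigroups generated by them, Pacific J. Math. 10 (1960), 419--437.

\bibitem{AKPS} T. M. Atanackovi\'c, S. Konjik, S. Pilipovi\'c, S. Simi\'c, Variational problems with fractional derivatives: invariance conditions and N\"other's theorem, Nonlinear Anal. 71 (2009), 1504--1517.

\bibitem{Luk} S. Yu. Lukashchuk, Conservation laws for time-fractional subdiffusion and diffusion-wave equations, Nonlinear Dynam. 80 (2015), 791--802.

\bibitem{Kr} M. A. Krasnosel'skii, Positive Solutions of Operator Equations, Noordhoff, Groningen, 1964.

\bibitem{Ka} T. Kato, Note on fractional powers of linear operators, Proc. Japan Acad. 36 (1960), 94--96.

\bibitem{Kru} S. N. Kruzhkov, First order quasilinear equations in several independent variables, Math. USSR Sb. 10 (1970), 217--243.

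\end{thebibliography}

\end{document}
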